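\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator*{\wlim}{w-lim}

\numberwithin{equation}{section}
\begin{document}
\title{The Weyl--von Neumann--Voiculescu theorem on $L^{p}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $1<p<\infty$, $p\neq 2$. We prove a version of Voiculescu's absorption theorem for every separable algebra of operators on $L^{p}[0,1]$. In particular, every operator on $L^{p}[0,1]$ becomes reducible, with uniform bounds, after a small compact perturbation. We then classify all multiplication operators and all aperiodic invertible isometries on $L^{p}[0,1]$, both up to similarity modulo compact operators and up to approximate similarity. For a multiplication operator, the complete invariant is the spectral measure class together with the multiplicity function up to a bounded factor. This answers a question of Boedihardjo.
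\end{abstract}
\maketitle

\section{Introduction}
By the Weyl--von Neumann--Berg theorem \cite{Berg}, two normal operators on $l^{2}$ with the same essential spectrum are unitarily equivalent modulo compact operators, whatever their spectral measures and multiplicities. Voiculescu \cite{Voiculescu} traced this to an absorption phenomenon that needs no commutativity. If $\cA\subset B(l^{2})$ is a separable unital $C^{*}$-algebra and $\rho$ is a unital representation of $\cA$ on $l^{2}$ that vanishes on the compact operators in $\cA$, then $\mathrm{id}$ and $\mathrm{id}\oplus\rho$ are unitarily equivalent up to arbitrarily small compact perturbations. It follows that the reducible operators are dense, which was the eighth problem of Halmos \cite{Halmos}.

The closest earlier results for $p\neq 2$ are due to Boedihardjo. In \cite{B1} he proved a version of Voiculescu's theorem on the sequence space $l^{p}$. In \cite{B2} he classified the operators $f(z)\mapsto zf(z)$ on $L^{p}(\mu)$ and found that the class of the nonatomic part of $\mu$ survives compact perturbations. These operators have multiplicity one, and already multiplicity two was left open. Problem 1 of \cite{B2} asks whether $M\oplus M$ is similar to a compact perturbation of $M$, where $M$ is multiplication by the variable on $L^{p}=L^{p}[0,1]$.

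We develop the absorption theory on $L^{p}$ for arbitrary operators and derive the classification from it. Throughout, $1<p<\infty$ and $p\neq 2$. For an operator $S$ on $L^{p}(l^{2})$, let $S^{\infty}=S\otimes I$ be its amplification to $L^{p}(l^{2}\otimes l^{2})$.

\begin{theorem}\label{main1}
Let $\cA$ be a separable closed unital subalgebra of $B(L^{p})$. There is a contractive unital homomorphism $\rho:\cA\to B(L^{p}(l^{2}))$ with the following properties.
\begin{enumerate}[(i)]
\item $\rho(T)=0$ if and only if $T$ factors through $l^{p}$.
\item There are isomorphisms $W_{n}:L^{p}\to L^{p}\oplus L^{p}(l^{2}\otimes l^{2})$ with $\|W_{n}\|\|W_{n}^{-1}\|\leq C(p)$ such that, for every $T\in\cA$, the operators
\[W_{n}TW_{n}^{-1}-\big(T\oplus\rho(T)^{\infty}\big)\]
are compact and tend to $0$ in norm.
\end{enumerate}
\end{theorem}

The kernel in (i) is the smallest one compatible with (ii). Indeed, if $S\neq 0$ then $S^{\infty}$ is bounded below on a copy of $l^{2}$, and no compact perturbation of an operator that factors through $l^{p}$ has this property. Since $L^{p}(l^{2})$ is isomorphic to $L^{p}$, we obtain an answer to Halmos's problem on $L^{p}$.

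\begin{corollary}\label{reducible}
For every $T\in B(L^{p})$ and $\epsilon>0$, there is a compact operator $K$ with $\|K\|<\epsilon$ such that $T+K$ commutes with a projection of norm at most $C(p)$ whose range and kernel are isomorphic to $L^{p}$.
\end{corollary}

Multiplication operators and invertible isometries are the $L^{p}$ counterparts of normal and unitary operators, and we treat them together. Let $G$ be a countable group. A {\it system} $\bX$ consists of a standard nonatomic probability space $(X,\mu)$, a representation $g\mapsto U_{g}$ of $G$ by invertible isometries of $L^{p}(X)$, and a multiplication operator $M_{\phi}$ with $\phi\in L^{\infty}(X)$. We regard $\bX$ as the family of operators formed by the $U_{g}$ and $M_{\phi}$. By the Banach--Lamperti theorem \cite{Lamperti}, there are a nonsingular Borel action of $G$ on $X$ and a cocycle $c$ of modulus one such that
\begin{equation}\label{lamperti}
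(U_{g}f)(gx)=j_{g}(x)^{-1/p}c(g,x)f(x),\quad\text{where }\mu(gA)=\int_{A}j_{g}\,d\mu.
\end{equation}
Let $\bY$ be a second system, with data $(Y,\nu)$, $U_{g}'$, $\psi$, $j_{g}'$, $c'$. Write $\bX\prec\bY$ if there is a Borel probability measure $\lambda$ on $X\times Y$ such that
\begin{enumerate}[(a)]
\item the first marginal of $\lambda$ is $\mu$, and the second is absolutely continuous with respect to $\nu$;
\item $\lambda(gD)=\int_{D}j_{g}(x)\,d\lambda(x,y)$ for all $g$ and all Borel sets $D$, where $G$ acts diagonally;
\item $\lambda$ is concentrated on a Borel set $\Omega\subset\{(x,y):\phi(x)=\psi(y)\}$ whose sections $\Omega_{y}=\{x:(x,y)\in\Omega\}$ have bounded finite cardinality.
\end{enumerate}
In words, $X$ is a factor of a finite extension of an invariant part of $Y$. The relation depends only on the measure classes, and the phases $c,c'$ play no role in it.

\begin{theorem}\label{main2}
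Let $\bX$ and $\bY$ be systems over a countable amenable group $G$. The following statements are equivalent.
\begin{enumerate}[(i)]
\item $\bX$ and $\bY$ are approximately similar.
\item $\bX$ and $\bY$ are similar modulo compact operators.
\item $\bX$ and $\bY$ are similar modulo operators that factor through $l^{p}$.
\end{enumerate}
They imply the following statement, and they are equivalent to it if both actions are essentially free.
\begin{enumerate}
\item[(iv)] $\bX\prec\bY$ and $\bY\prec\bX$.
\end{enumerate}
\end{theorem}

When $G$ is trivial, this is a complete multiplicity theory modulo compact operators. For $\phi\in L^{\infty}[0,1]$, let $\mu_{\phi}$ be the distribution of $\phi$, and consider the conditional measure of Lebesgue measure given $\phi=z$. Let $m_{\phi}(z)\in\{1,2,\ldots,\aleph_{0}\}$ be its number of atoms if it is purely atomic, and let $m_{\phi}(z)=\mathfrak{c}$ otherwise.

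\begin{corollary}\label{multiplicity}
For $\phi,\psi\in L^{\infty}[0,1]$, the following statements are equivalent.
\begin{enumerate}[(i)]
\item $M_{\phi}$ and $M_{\psi}$ are approximately similar on $L^{p}$.
\item $M_{\phi}$ and $M_{\psi}$ are similar modulo compact operators on $L^{p}$.
\item $\mu_{\phi}$ and $\mu_{\psi}$ are equivalent, and there is an integer $N$ such that $m_{\phi}\leq Nm_{\psi}$ and $m_{\psi}\leq Nm_{\phi}$ almost everywhere, as cardinals.
\end{enumerate}
\end{corollary}

Thus $M\oplus M$ is approximately similar to $M$, and Problem 1 of \cite{B2} has a positive answer. However, no two of the operators $M$, $M\otimes I$ on $L^{p}(l^{p})$, and $M\otimes I$ on $L^{p}(L^{p})$ are similar modulo compact operators. Their multiplicities are $1$, $\aleph_{0}$ and $\mathfrak{c}$.

When $G=\mathbb{Z}$ and $\phi=\psi=0$, Theorem \ref{main2} classifies the invertible isometries whose underlying transformations are aperiodic. For instance, multiplying such an isometry by a function of modulus one does not change its class. Here is another special case.

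\begin{corollary}\label{ergodic}
The Koopman operators on $L^{p}$ of two ergodic invertible measure preserving transformations of $[0,1]$ are approximately similar, or equivalently similar modulo compact operators, if and only if each transformation is a factor of a finite-to-one extension of the other.
\end{corollary}

For $p=2$ all these Koopman operators fall into a single class. For $p\neq 2$, the irrational rotations by $\alpha$ and $\alpha'$ are in the same class exactly when $1,\alpha,\alpha'$ are rationally dependent. In that case Haar measure on the closed subgroup of $\mathbb{T}^{2}$ generated by $(\alpha,\alpha')$ is a common finite extension, and otherwise the only joining is the product. Finite extensions preserve entropy, so by Ornstein's theorem \cite{Ornstein}, Bernoulli shifts are in the same class exactly when they have the same entropy.

Section 2 contains the proof of Theorem \ref{main1}. The homomorphism $\rho$ is an $L^{p}$ analogue of Calkin's representation on weakly null sequences \cite{Calkin}, and the use of quasicentral approximate units comes from Arveson's proof of Voiculescu's theorem \cite{Arveson}. Section 3 contains the proofs of Theorem \ref{main2} and its corollaries. There we use two ideas from the isomorphic theory of function spaces: averaging square functions over fine partitions, as in Johnson, Maurey, Schechtman and Tzafriri \cite{JMST}, and passing to the atomic part of an operator, as in Kalton \cite{Kalton2}. Section 4 lists questions that we could not settle.

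We now fix notation. Scalars are complex, $\frac{1}{p}+\frac{1}{q}=1$, and $C$ denotes constants that depend only on $p$. For functions with values in a Hilbert space, $|\xi|$ and $(\xi|\eta)$ are the pointwise norm and inner product. Adjoints refer to the pairing $\langle\xi,\eta\rangle=\int(\xi|\eta)$. We use the Marcinkiewicz--Zygmund inequality
\begin{equation}\label{MZ}
\Big\|\Big(\sum|Tf_{i}|^{2}\Big)^{1/2}\Big\|_{s}\leq\|T\|\,\Big\|\Big(\sum|f_{i}|^{2}\Big)^{1/2}\Big\|_{s}
\end{equation}
for operators between $L^{s}$ spaces. By the Khintchine--Kahane inequality, $S^{\infty}=S\otimes I_{l^{2}}$ also satisfies $\|S^{\infty}\|\leq C\|S\|$ for operators between Hilbert space valued $L^{p}$ spaces. See \cite{HNVW} for these facts and for the martingale inequalities below.

Let $S=(S_{a})$ and $T=(T_{a})$ be families of operators on two Banach spaces. They are {\it similar modulo} a class of operators if there is an isomorphism $W$ such that every $WS_{a}-T_{a}W$ is in that class. An {\it approximate intertwiner} from $S$ to $T$ is a bounded sequence $(V_{n})$ of operators such that, for each $a$, the operators $V_{n}S_{a}-T_{a}V_{n}$ are compact and tend to $0$ in norm. The families are {\it approximately similar} if the $V_{n}$ can be chosen invertible with $\sup\|V_{n}^{-1}\|<\infty$.

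We call $S$ a {\it retract} of $T$ if there are approximate intertwiners $(V_{n})$ from $S$ to $T$ and $(R_{n})$ from $T$ to $S$ with $R_{n}V_{n}=I$. It is an {\it exact retract} if single operators $V,R$ that intertwine exactly can be used. Both relations are transitive.

\section{Proof of Theorem \ref{main1}}
By taking adjoints, we may assume that $p>2$. Let $\EE_{l}$ be the conditional expectation with respect to the dyadic intervals of length $2^{-l}$. If $l_{0}<\ldots<l_{m}$ and $f_{i}$ is in the range of $\Delta_{i}=\EE_{l_{i}}-\EE_{l_{i-1}}$, then Burkholder's inequality gives
\begin{equation}\label{burk}
\Big\|\sum f_{i}\Big\|_{s}\leq C(s)\Big\|\Big(\sum|f_{i}|^{2}\Big)^{1/2}\Big\|_{s},\quad 1<s<\infty.
\end{equation}
The Haar functions, tensored with an orthonormal basis of $l^{2}$, form an unconditional basis of $L^{s}(l^{2})$, which we call its Haar basis.

Fix a free ultrafilter $\mathcal{U}$ on $\mathbb{N}$. Limits of sequences $z=(z_{n})$ of functions are taken along $\mathcal{U}$, and ``weakly null'' has the corresponding meaning. A property holds for {\it most} $\bn=(n_{1},\ldots,n_{m})$ if it holds for $\mathcal{U}$-almost every $n_{1}$, then for $\mathcal{U}$-almost every $n_{2}$, and so on. The associated iterated limit is written $\lim_{\bn}$.

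Since each $\EE_{l}$ has finite rank, we have the usual gliding hump principle. Given $m$, $l_{0}$, $\delta>0$ and finitely many bounded weakly null sequences $z$, each in some $L^{s}$, for most $\bn$ there are $l_{0}<l_{1}<\ldots<l_{m}$ such that
\begin{equation}\label{hump}
\|z_{n_{i}}-\Delta_{i}z_{n_{i}}\|_{s}<\delta\quad\text{for all these $z$ and all }i\leq m.
\end{equation}
Together with (\ref{burk}), this shows that every bounded sequence $z$ in $L^{s}$, $1<s<\infty$, satisfies
\begin{equation}\label{lln}
\lim_{m\to\infty}\lim_{\bn}\Big\|\frac{1}{m}\sum_{i=1}^{m}z_{n_{i}}-\wlim z_{n}\Big\|_{s}=0.
\end{equation}

For $s\in\{p,q\}$ and a bounded sequence $z$ in $L^{s}$, define
\[N_{s}(z)=\limsup_{m\to\infty}\lim_{\bn}\Big\|\Big(\frac{1}{m}\sum_{i=1}^{m}|z_{n_{i}}|^{2}\Big)^{1/2}\Big\|_{s}\in[0,\infty].\]
This is a seminorm where it is finite, and it vanishes on sequences that tend to $0$ in $L^{s}$. Operators act on sequences termwise. By (\ref{MZ}) and by the Cauchy--Schwarz and H\"older inequalities,
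\begin{equation}\label{basic}
N_{s}(Tz)\leq\|T\|N_{s}(z),\qquad|\lim\langle z_{n},w_{n}\rangle|\leq N_{p}(z)N_{q}(w).
\end{equation}
Taking one of the two sequences constant, we see that $\|\wlim z_{n}\|_{s}\leq N_{s}(z)$.

Let $\cB$ be the space of weakly null sequences that are bounded in $L^{t}$ for every $t<\infty$. For $x,y\in\cB$, put $[x,y]=\wlim x_{n}\overline{y_{n}}$. By (\ref{lln}),
\begin{equation}\label{formula}
N_{p}(z)=\big\|\wlim|z_{n}|^{2}\big\|_{p/2}^{1/2},\qquad N_{s}(x)=\big\|[x,x]^{1/2}\big\|_{s},
\end{equation}
for every bounded sequence $z$ in $L^{p}$, every $x\in\cB$ and $s\in\{p,q\}$.

\begin{lemma}\label{density}
Every bounded weakly null sequence in $L^{p}$ is in the $N_{p}$-closure of $\cB$. If $T\in B(L^{p})$ and $x\in\cB$, then $T^{*}x$ is in the $N_{q}$-closure of $\cB$.
\end{lemma}
\begin{proof}
It is enough to approximate by uniformly bounded sequences. Indeed, if $z$ is weakly null and $b$ is uniformly bounded with weak limit $u$, then $b-u\in\cB$ and $\|u\|_{s}\leq N_{s}(b-z)$.

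Let $z$ be bounded in $L^{p}$. The functions $v_{k}=\wlim_{n}|z_{n}|^{2}1_{\{|z_{n}|>k\}}\in L^{p/2}$ decrease with $k$, and $\int v_{k}\leq k^{2-p}\sup\|z_{n}\|_{p}^{p}$. So $\|v_{k}\|_{p/2}\to 0$, and the first assertion follows from (\ref{formula}).

Now let $z=T^{*}x$. By (\ref{MZ}) and $q<2$,
\[\Big\|\Big(\sum|\alpha_{n}z_{n}|^{2}\Big)^{1/2}\Big\|_{q}\leq\|T\|\sup_{n}\|x_{n}\|_{2}\Big(\sum|\alpha_{n}|^{2}\Big)^{1/2}\]
for all scalars $\alpha_{n}$. By Maurey's factorization theorem \cite{Maurey}, an inequality of this form implies that $z_{n}=gh_{n}$, where $h$ is bounded in $L^{2}$, $0\leq g\in L^{\kappa}$ and $\frac{1}{\kappa}=\frac{1}{q}-\frac{1}{2}$. H\"older's inequality gives
\begin{equation}\label{holder}
N_{q}(fw)\leq\|f\|_{\kappa}\lim\|w_{n}\|_{2}
\end{equation}
for $f\in L^{\kappa}$ and $w$ bounded in $L^{2}$. Hence it suffices to approximate $g_{0}h$, where $g_{0}$ is a bounded truncation of $g$.

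In the Hilbert space ultrapower of $L^{2}$, write $h=h'+h''$, where $h'$ is in the closure of the uniformly bounded sequences and $h''$ is orthogonal to them. Pairing $h''$ with its sequence of signs gives $\lim\|h_{n}''\|_{1}=0$. By interpolation $\lim\|h_{n}''\|_{q}=0$, so $N_{q}(g_{0}h'')=0$. By (\ref{holder}), $g_{0}h'$ is an $N_{q}$-limit of uniformly bounded sequences.
\end{proof}

\begin{lemma}\label{rep}
Let $\cA$ be as in Theorem \ref{main1} and let $\mathcal{C}\subset\cB$ be countable. There are a subspace $\cB_{0}\subset\cB$ containing $\mathcal{C}$, a linear map $\iota:\cB_{0}\to L^{p}(l^{2})$ with dense range, and a contractive unital homomorphism $\rho:\cA\to B(L^{p}(l^{2}))$ such that $(\iota x|\iota y)=[x,y]$ and
\begin{equation}\label{repeq}
\|\rho(T)\iota x-\iota y\|_{p}=N_{p}(Tx-y),\qquad\|\rho(T)^{*}\iota x-\iota y\|_{q}=N_{q}(T^{*}x-y)
\end{equation}
for all $x,y\in\cB_{0}$ and $T\in\cA$. Moreover, $\rho(T)=0$ if and only if $T$ factors through $l^{p}$.
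\end{lemma}
\begin{proof}
Put $\|T\|_{\cB}=\sup\{N_{p}(Tx):x\in\cB,\,N_{p}(x)\leq 1\}\leq\|T\|$. By Lemma \ref{density} and (\ref{formula}), $\|T\|_{\cB}=0$ exactly when $\lim\|Tz_{n}\|_{2}=0$ for every bounded weakly null $z$ in $L^{p}$, that is, when $T:L^{p}\to L^{2}$ is compact. A theorem of Johnson \cite{Johnson} says that, for $p>2$, an operator into $L^{p}$ is compact as an operator into $L^{2}$ if and only if it factors through $l^{p}$.

Let $\cA_{0}$ be a countable dense subset of $\cA$, and let $\mathsf{r}_{n}$ be the Rademacher functions. Using Lemma \ref{density} and adjoining countably many sequences at each of countably many steps, we find a subspace $\cB_{0}\supset\mathcal{C}$ of countable dimension such that
\begin{itemize}
\item $\cB_{0}$ contains $(\mathsf{r}_{n+j})_{n}$ for every $j\geq 1$;
\item $\cB_{0}$ is stable under multiplication by indicators of dyadic intervals;
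\item for $T\in\cA_{0}$, the supremum defining $\|T\|_{\cB}$ may be taken over $\cB_{0}$;
\item for $T\in\cA_{0}$, the space $T\cB_{0}$ is in the $N_{p}$-closure of $\cB_{0}$, and $T^{*}\cB_{0}$ is in its $N_{q}$-closure.
\end{itemize}
By continuity, the last two properties hold for all $T\in\cA$.

Let $(x_{i})$ be a linear basis of $\cB_{0}$. For almost every $\omega$, the matrix $([x_{i},x_{j}](\omega))$ is positive semidefinite. It has infinite rank because of the Rademacher sequences. The Gram--Schmidt process, carried out pointwise, gives measurable $l^{2}$-valued functions $\iota x_{i}$ that have this Gram matrix and whose values at almost every point span a dense subspace of $l^{2}$. Extend $\iota$ linearly. For a dyadic indicator $\chi$, computing pointwise norms shows that $\iota(\chi x)=\chi\,\iota x$. A function that annihilates the range of $\iota$ is therefore pointwise orthogonal to every $\iota x_{i}$, so it is zero. Thus the range is dense in $L^{p}(l^{2})$, and hence in $L^{q}(l^{2})$.

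By (\ref{formula}), $\iota$ identifies $L^{s}(l^{2})$ with the Hausdorff completion of $(\cB_{0},N_{s})$. By (\ref{basic}) and the invariance of the closures, $T$ induces an operator $\rho(T)$ on $L^{p}(l^{2})$ of norm $\|T\|_{\cB}$, and $T^{*}$ induces an operator on $L^{q}(l^{2})$. The map $\rho$ is a unital homomorphism. The pairing $\lim\langle z_{n},w_{n}\rangle$ is continuous by (\ref{basic}) and equals $\langle\iota z,\iota w\rangle$ on $\cB_{0}$, so the second operator is $\rho(T)^{*}$. This proves (\ref{repeq}).
\end{proof}

For the rest of this section, $\rho$ is any homomorphism given by Lemma \ref{rep}. The next lemma copies a finite dimensional part of $\rho$ into the tail of the Haar basis of $L^{p}$. Its first assertion is what will allow us to add up infinitely many such copies.

\begin{lemma}\label{local}
Let $F\subset L^{p}(l^{2})$ be a finite dimensional subspace, $Q\subset F$ a bounded set, and $\mathcal{F}\subset\cA$ a finite set. Let $l_{0}\geq 0$ and $\epsilon>0$. There are $l_{0}<l_{1}<\ldots<l_{m}$ and linear maps $v_{i}:F\to\Delta_{i}L^{p}$ such that, with $v=\sum v_{i}$, the following hold for all $\xi,\eta\in Q$ and $T\in\mathcal{F}$:
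\begin{enumerate}[(a)]
\item $\big\|(\sum_{i}|v_{i}\xi|^{2})^{1/2}-|\xi|\big\|_{p}\leq\epsilon$;
\item $|\langle v\xi,v\eta\rangle-\langle\xi,\eta\rangle|\leq\epsilon$;
\item $\|Tv\xi-v\eta\|_{p}\leq C\|\rho(T)\xi-\eta\|_{p}+\epsilon$;
\item $\|T^{*}v\xi-v\eta\|_{q}\leq C\|\rho(T)^{*}\xi-\eta\|_{q}+\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $Q$ is a ball centered at $0$. Let $\delta>0$. We write $o(1)$ for quantities that tend to $0$ with $\delta$, for fixed $F,Q,\mathcal{F}$. Choose a finite $\delta$-net $Q_{0}$ in $Q$ and a linear map $x:F\to\cB_{0}$ with $\|\iota x(\xi)-\xi\|_{p}<\delta$ on $Q$. For $\bn\in\mathbb{N}^{m}$, put
\[u_{i}\xi=m^{-1/2}x(\xi)_{n_{i}}.\]
Fix a sufficiently large $m$. By (\ref{lln}), applied to products of the sequences $x(\xi)$ and their conjugates for $\xi$ in a basis of $F$, most $\bn$ satisfy
\begin{equation}\label{gram}
\Big\|\sum_{i}|u_{i}\xi|^{2}-|\iota x(\xi)|^{2}\Big\|_{p/2}<\delta,\quad\xi\in Q.
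\end{equation}
By (\ref{repeq}) and the definition of $N_{p}$, most $\bn$ also satisfy
\begin{equation}\label{error}
\Big\|\Big(\sum_{i}|Tu_{i}\xi-u_{i}\eta|^{2}\Big)^{1/2}\Big\|_{p}<\|\rho(T)\iota x(\xi)-\iota x(\eta)\|_{p}+\delta
\end{equation}
for $\xi,\eta\in Q_{0}$ and $T\in\mathcal{F}$, as well as the same inequalities with $T^{*},\rho(T)^{*},q$. By (\ref{hump}), we can choose such an $\bn$ and $l_{1}<\ldots<l_{m}$ so that
\[\sum_{i}\big(\|(I-\Delta_{i})u_{i}\xi\|_{p}+\|(I-\Delta_{i})Tu_{i}\xi\|_{p}+\|(I-\Delta_{i})T^{*}u_{i}\xi\|_{q}\big)<\delta\]
for $\xi\in Q$ and $T\in\mathcal{F}$. Take $v_{i}=\Delta_{i}u_{i}$.

From (\ref{gram}) and $|\sqrt{a}-\sqrt{b}|\leq\sqrt{|a-b|}$ we get (a) with error $o(1)$. The ranges of the $\Delta_{i}$ are orthogonal, so $\|v\xi\|_{2}=\|\xi\|_{2}+o(1)$, and (b) follows by polarization. For $\xi,\eta\in Q_{0}$, the function $Tv\xi-v\eta$ differs from $\sum\Delta_{i}(Tu_{i}\xi-u_{i}\eta)$ by $o(1)$ in $L^{p}$. So (\ref{burk}) and (\ref{error}) give (c) on $Q_{0}$ with error $o(1)$, and (d) is obtained in the same way. By (a) and (\ref{burk}), the norm of $v:F\to L^{p}$ stays bounded as $\delta\to 0$. Hence (c) and (d) extend from $Q_{0}$ to $Q$. Now take $\delta$ small.
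\end{proof}

\begin{lemma}\label{quasi}
Let $S_{1},S_{2},\ldots\in B(L^{p}(l^{2}))$, $K\in\mathbb{N}$ and $\epsilon>0$. There are finite rank operators $d_{k},\tilde{d}_{k}$, $k\geq 1$, diagonal in the Haar basis with nonnegative entries, such that
\[\sum_{k}d_{k}=I,\qquad\sum_{k}\tilde{d}_{k}\leq 3I,\qquad\tilde{d}_{k}d_{k}=d_{k}\]
entrywise, each basis vector is annihilated by all but finitely many of them, and
\[\|[d_{k},S_{a}]\|,\ \|[\tilde{d}_{k},S_{a}]\|\leq\epsilon 2^{-k},\quad a\leq K+k.\]
\end{lemma}
\begin{proof}
Let $P_{n}$ be the basis projections. The commutators $[P_{n},S_{a}]$ are compact and tend to $0$ in the weak operator topology. On a reflexive space, such a sequence is weakly null in the Banach space of compact operators \cite{Kalton1}. By Mazur's theorem, there are $N_{1}<N_{2}<\ldots$ and operators $\pi_{k}\in\mathrm{conv}\{P_{n}:N_{k}\leq n<N_{k+1}\}$ such that $\|[\pi_{k},S_{a}]\|\leq\epsilon 2^{-k-3}$ for $a\leq K+k+2$. Put $\pi_{0}=\pi_{-1}=0$, $d_{k}=\pi_{k}-\pi_{k-1}$ and $\tilde{d}_{k}=\pi_{k+1}-\pi_{k-2}$. The required identities follow from $\pi_{l}\pi_{k}=\pi_{k}$ for $l>k$.
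\end{proof}

\begin{lemma}\label{retract}
The family $(\rho(T)^{\infty})_{T\in\cA}$ is a retract of the family $(T)_{T\in\cA}$, by means of operators of norm at most $C$.
\end{lemma}
\begin{proof}
Let $(T_{a})$ be a dense sequence in $\cA$. Fix $K\geq 2$ and put $\epsilon=1/K$. For each $l\geq 1$, apply Lemma \ref{quasi} to the $\rho(T_{a})$, with $K+l$ and $\epsilon 2^{-l}$. This gives operators $d_{\alpha},\tilde{d}_{\alpha}$ indexed by pairs $\alpha=(l,k)$. Put $\epsilon_{\alpha}=\epsilon 2^{-l-k}$ and $\mathcal{F}_{\alpha}=\{T_{a}:a\leq K+l+k\}$.

Write elements of $L^{s}(l^{2}\otimes l^{2})$ as sequences $\xi=(\xi_{l})$ in $L^{s}(l^{2})$. For every choice of signs, the operator $\xi\mapsto(\sum_{k}\pm d_{(l,k)}\xi_{l})_{l}$ is diagonal in the Haar basis with entries bounded by $3$, and so is its analogue for $\tilde{d}$. Averaging over the signs gives
\begin{equation}\label{square}
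\Big\|\Big(\sum_{\alpha}|d_{\alpha}\xi_{l}|^{2}\Big)^{1/2}\Big\|_{p}\leq C\|\xi\|_{p},\qquad\Big\|\Big(\sum_{\alpha}|\tilde{d}_{\alpha}\eta_{l}|^{2}\Big)^{1/2}\Big\|_{q}\leq C\|\eta\|_{q}.
\end{equation}

Let $F_{\alpha}$ be the range of $\tilde{d}_{\alpha}$. Let $Q_{\alpha}\subset F_{\alpha}$ be the union of the images of the unit ball of $L^{p}(l^{2})$ under $d_{\alpha}$ and $d_{\alpha}\rho(T)$, and of the unit ball of $L^{q}(l^{2})$ under $\tilde{d}_{\alpha}$ and $\tilde{d}_{\alpha}\rho(T)^{*}$, for $T\in\mathcal{F}_{\alpha}$. Enumerate the pairs $\alpha$, and apply Lemma \ref{local} to $F_{\alpha},Q_{\alpha},\mathcal{F}_{\alpha},\epsilon_{\alpha}$ in turn, each time starting after the Haar levels already used. Call the resulting maps $v_{\alpha}=\sum_{i}v_{\alpha,i}$, and define
\[V\xi=\sum_{\alpha}v_{\alpha}d_{\alpha}\xi_{l},\qquad V'\eta=\sum_{\alpha}v_{\alpha}\tilde{d}_{\alpha}\eta_{l}.\]
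If $\|\xi\|_{p}\leq 1$, then by (\ref{burk}), Lemma \ref{local}(a) and (\ref{square}), every partial sum of the first series has norm at most
\[C\Big\|\Big(\sum_{\alpha,i}|v_{\alpha,i}d_{\alpha}\xi_{l}|^{2}\Big)^{1/2}\Big\|_{p}\leq C\Big\|\Big(\sum_{\alpha}|d_{\alpha}\xi_{l}|^{2}\Big)^{1/2}\Big\|_{p}+C\sum_{\alpha}\epsilon_{\alpha}\leq C.\]
The series is finite on each basis vector, so it converges strongly to an operator $V:L^{p}(l^{2}\otimes l^{2})\to L^{p}$ of norm at most $C$. Likewise $V':L^{q}(l^{2}\otimes l^{2})\to L^{q}$ has norm at most $C$. Put $R=(V')^{*}$.

We have
\[(TV-V\rho(T)^{\infty})\xi=\sum_{\alpha}\big(Tv_{\alpha}d_{\alpha}-v_{\alpha}d_{\alpha}\rho(T)\big)\xi_{l}.\]
Each term has finite rank. If $T\in\mathcal{F}_{\alpha}$, then by Lemma \ref{local}(c) its norm is at most $C\|[\rho(T),d_{\alpha}]\|+\epsilon_{\alpha}\leq C\epsilon_{\alpha}$. Hence $T_{a}V-V\rho(T_{a})^{\infty}$ is compact for every $a$, and has norm at most $C\epsilon$ for $a\leq K$. Since $\tilde{d}_{\alpha}^{*}=\tilde{d}_{\alpha}$, Lemma \ref{local}(d) gives the same conclusion for $RT_{a}-\rho(T_{a})^{\infty}R$.

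The ranges of different $v_{\alpha}$ are orthogonal, so
\[\langle(RV-I)\xi,\eta\rangle=\sum_{\alpha}\Big(\langle v_{\alpha}d_{\alpha}\xi_{l},v_{\alpha}\tilde{d}_{\alpha}\eta_{l}\rangle-\langle d_{\alpha}\xi_{l},\tilde{d}_{\alpha}\eta_{l}\rangle\Big).\]
By Lemma \ref{local}(b), the terms are finite rank forms of norm at most $\epsilon_{\alpha}$. Thus $RV-I$ is compact and has norm at most $\epsilon$. Replace $R$ by $(RV)^{-1}R$ and let $K\to\infty$. This gives the required approximate intertwiners for the $T_{a}$, and the uniform bounds extend the conclusion to all of $\cA$.
\end{proof}

The last lemma is Pe\l czy\'nski's decomposition method. It is used in a similar way in \cite{B2}.

\begin{lemma}\label{decomp}
Let $S,S',T$ be families. If $S$ is a retract of $T$ and $S$ is similar to $S\oplus S'$, then $T$ is approximately similar to $T\oplus S'$, with bounds that depend only on the bounds in the hypotheses.
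\end{lemma}
\begin{proof}
Let $\xi\mapsto(B_{1}\xi,B_{2}\xi)$ be the similarity, with inverse $(\xi,\eta)\mapsto A_{1}\xi+A_{2}\eta$. The operators
\[W_{n}f=\big((I-V_{n}R_{n})f+V_{n}B_{1}R_{n}f,\ B_{2}R_{n}f\big)\]
form an approximate intertwiner from $T$ to $T\oplus S'$. Since $R_{n}V_{n}=I$, they are invertible, with $W_{n}^{-1}(f,\eta)=(I-V_{n}R_{n})f+V_{n}(A_{1}R_{n}f+A_{2}\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $\rho$ from Lemma \ref{rep}, so that (i) holds. Splitting the second factor of $l^{2}\otimes l^{2}$ shows that $\rho^{\infty}$ is similar to $\rho^{\infty}\oplus\rho^{\infty}$. Lemmas \ref{retract} and \ref{decomp} give (ii).
\end{proof}

\section{Proof of Theorem \ref{main2}}
The operators $(U_{g}^{-1})^{*}$ and $M_{\overline{\phi}}$ form a system on $L^{q}$ with the same underlying action, and none of (i)--(iv) is affected by passing to it. So we again assume that $p>2$.

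A change of density lets us replace $\mu$ by any equivalent probability measure. Let $w_{0}$ be a probability on $G$ with full support, and replace $\mu$ by $\sum_{n\geq 1}2^{-n}w_{0}^{*n}*\mu$. Then $w_{0}(g)g_{*}\mu\leq 2\mu$ for all $g$, so each $j_{g}$ is bounded above and away from $0$. We do the same for $\nu$, and identify both measure spaces with $[0,1]$ and Lebesgue measure.

Let $\beta$ be a measurable cocycle on $G\times Y$ with values in the unitary group of $l^{2}$, so that $\beta(gh,y)=\beta(g,hy)\beta(h,y)$. Let $\bY^{\beta}$ be the family on $L^{p}(Y;l^{2})$ consisting of multiplication by $\psi$ and the isometries
\[(U_{g}^{\beta}\xi)(gy)=j_{g}'(y)^{-1/p}c'(g,y)\beta(g,y)\xi(y).\]
For the trivial cocycle, $\bY^{\beta}=\bY^{\infty}$.

\begin{lemma}\label{induce}
If $\bX\prec\bY$, then $\bX$ is an exact retract of $\bY^{\beta}$ for some $\beta$.
\end{lemma}
\begin{proof}
Take $\lambda$ and $\Omega$ as in the definition. Let $\sigma(D)=\int\#D_{y}\,d\nu(y)$ for Borel sets $D\subset\Omega$. By (a), $\lambda\ll\sigma$, and after shrinking $\Omega$ we may assume that the two measures are equivalent. Then (b) implies that $g\Omega_{y}=\Omega_{gy}$ for almost every $y$.

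Consider the system on $L^{p}(\Omega,\lambda)$ defined by the diagonal action, the phase $c(g,x)$ and the function $\phi(x)=\psi(y)$. By (b), the isometric inclusion of $L^{p}(X)$ intertwines $\bX$ with this system. The same is true for the adjoint families on $L^{q}$, so the conditional expectation onto $L^{p}(X)$ also intertwines. Thus $\bX$ is an exact retract of the system on $L^{p}(\Omega,\lambda)$.

Multiplication by $(d\lambda/d\sigma)^{1/p}$ maps $L^{p}(\Omega,\lambda)$ isometrically onto $L^{p}(\Omega,\sigma)$. The Radon--Nikodym cocycle of $\sigma$ is $j_{g}'(y)$, so the group now acts by
\[(U_{g}F)(gx,gy)=j_{g}'(y)^{-1/p}c(g,x)F(x,y).\]
Since $\#\Omega_{y}$ is bounded, the norm of $L^{p}(\Omega,\sigma)$ is equivalent to that of the space of $p$-integrable sections of the field of Hilbert spaces $l^{2}(\Omega_{y})$. The formula above is the twist of $\bY$ by the unitary cocycle $\delta_{x}\mapsto c(g,x)\overline{c'(g,y)}\delta_{gx}$. Add a summand $l^{2}$ with the trivial cocycle, and identify $l^{2}(\Omega_{y})\oplus l^{2}$ measurably with $l^{2}$.
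\end{proof}

\begin{lemma}\label{rokhlin}
Suppose that $\beta(g,y)=I$ whenever $gy=y$. Let $\cA$ be a separable closed unital subalgebra of $B(L^{p})$ containing $\bY$. For a suitable choice of $\mathcal{C}$ in Lemma \ref{rep}, $\bY^{\beta}$ is an exact retract of $\rho(\bY)$.
\end{lemma}
\begin{proof}
The operators in $\bY^{\beta}$ and their adjoints preserve $L^{\infty}(Y;l^{2})$. Choose a subspace $\mathcal{D}$ of $L^{\infty}(Y;l^{2})$ that is invariant under all of them, is dense in $L^{p}(Y;l^{2})$, and has a countable linear basis $(\xi_{i})$.

By the theorem of Connes, Feldman and Weiss \cite{CFW}, the orbit relation of a nonsingular action of a countable amenable group is, off a null set, an increasing union of Borel equivalence relations $\mathcal{R}_{n}$ with finite classes. Let $s_{n}(y)$ be the least point of the $\mathcal{R}_{n}$-class of $y$. Choose $\gamma_{n}(y)\in G$ measurably with $\gamma_{n}(y)y=s_{n}(y)$, and put $\beta_{n}(y)=\beta(\gamma_{n}(y),y)$. Since $\beta$ is trivial on stabilizers,
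\begin{equation}\label{equivariant}
\beta_{n}(gy)\beta(g,y)=\beta_{n}(y)\quad\text{if }(y,gy)\in\mathcal{R}_{n}.
\end{equation}
Define
\[(J_{n}\xi)(y)=\sum_{k=1}^{L_{n}}\mathsf{r}_{M_{n}+k}(s_{n}(y))\,\big(\beta_{n}(y)\xi(y)\big)_{k},\]
where the integers $L_{n}$ and $M_{n}$ are chosen as follows.

Let $\zeta_{i}$ be the function formed by the first $L_{n}$ coordinates of $\beta_{n}\xi_{i}$. Take $L_{n}$ so large that $\|(\zeta_{i}|\zeta_{i'})-(\xi_{i}|\xi_{i'})\|_{1}<1/n$ for $i,i'\leq n$. Since $(s_{n})_{*}\nu\ll\nu$, every nontrivial product of distinct functions $\mathsf{r}_{M+k}\circ s_{n}$ tends weak$^{*}$ to $0$ as $M\to\infty$. Therefore, with $n$ fixed and $M_{n}\to\infty$, we have $J_{n}\xi_{i}\to 0$ and $J_{n}\xi_{i}\,\overline{J_{n}\xi_{i'}}\to(\zeta_{i}|\zeta_{i'})$ weakly. For each integer $t$, expanding the power also shows that $\int|J_{n}\xi_{i}|^{2t}$ tends to the corresponding moment with independent signs. By Khintchine's inequality, that moment is at most $C(t)\|\xi_{i}\|_{\infty}^{2t}$. Take $M_{n}$ so large that all these limits are attained within $1/n$ for $i,i',t\leq n$, the weak limits being tested on the first $n$ Haar functions.

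It follows that $J\xi=(J_{n}\xi)_{n}$ defines a linear map $J:\mathcal{D}\to\cB$ with $[J\xi,J\eta]=(\xi|\eta)$. Let $\mathcal{C}=\{J\xi_{i}:i\geq 1\}$. Then $\iota J$ preserves pointwise inner products. It extends to isometries $V$ of $L^{p}(l^{2})$ and $V'$ of $L^{q}(l^{2})$, and $(V')^{*}V=I$.

Let $T$ be a member of $\bY$, let $S$ be the corresponding member of $\bY^{\beta}$, and let $\xi\in\mathcal{D}$. By (\ref{equivariant}), $TJ_{n}\xi-J_{n}S\xi$ vanishes outside a set whose measure tends to $0$. This sequence is bounded in $L^{2p}$, so it tends to $0$ in $L^{p}$. By (\ref{repeq}), $\rho(T)V=VS$. The adjoint of $U_{g}'$ is given by (\ref{lamperti}) with $g^{-1}$ and $q$ in place of $g$ and $p$, and similarly for $U_{g}^{\beta}$. So the same argument gives $\rho(T)^{*}V'=V'S^{*}$. Thus $V$ and $(V')^{*}$ are the required operators.
\end{proof}

We turn to the necessity of (iv). Put $r=p/2>1$. Let $\widetilde{U}_{g}$ be the positive isometry of $L^{r}(X)$ determined by $\widetilde{U}_{g}|f|^{2}=|U_{g}f|^{2}$, and define $\widetilde{U}_{g}'$ on $L^{r}(Y)$ in the same way. Let $\mathcal{P}_{n}$ be the $n$th dyadic partition of $X$.

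\begin{lemma}\label{positive}
Suppose that $\bX$ and $\bY$ are similar modulo compact operators. There are a positive operator $\Phi:L^{r}(X)\to L^{r}(Y)$ and a constant $b\geq 1$ such that $\Phi\widetilde{U}_{g}=\widetilde{U}_{g}'\Phi$ for all $g$, $\Phi M_{\phi}=M_{\psi}\Phi$, and
\begin{equation}\label{cone}
b^{-1}\|h\|_{r}^{r}\leq\|\Phi h\|_{r}^{r}\leq b\|h\|_{r}^{r},\quad h\geq 0.
\end{equation}
\end{lemma}
\begin{proof}
We first note that, for every compact $K:L^{p}(X)\to L^{p}(Y)$ and every $f\in L^{p}(X)$,
\begin{equation}\label{compact}
\Big\|\Big(\sum_{A\in\mathcal{P}_{n}}|K(1_{A}f)|^{2}\Big)^{1/2}\Big\|_{p}\to 0.
\end{equation}
By (\ref{MZ}) and the approximation property, it suffices to check this when $K$ has rank one. It then follows from $\sum_{A}|\int_{A}u|^{2}\leq\|u\|_{1}\max_{A}\int_{A}|u|\to 0$ for $u\in L^{1}$.

Let $W:L^{p}(X)\to L^{p}(Y)$ be an isomorphism that intertwines $\bX$ and $\bY$ modulo compact operators. Define
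\[B(f,f')=\wlim_{n}\sum_{A\in\mathcal{P}_{n}}W(1_{A}f)\,\overline{W(1_{A}f')}\in L^{r}(Y),\]
the limit being along $\mathcal{U}$. By (\ref{MZ}), $\|B(f,f')\|_{r}\leq\|W\|^{2}\|f\|_{p}\|f'\|_{p}$. For dyadic step functions, $B(f,f')=B(f\overline{f'},1)$. Every dyadic step function $h$ can be written as $f\overline{f'}$ with $|f|=|f'|=|h|^{1/2}$. Hence there is a bounded positive operator $\Phi_{0}:L^{r}(X)\to L^{r}(Y)$ with $\Phi_{0}(f\overline{f'})=B(f,f')$ for all $f,f'\in L^{p}(X)$.

The operator $WM_{\phi\circ g}-M_{\psi\circ g}W$ is compact for every $g$, because $M_{\phi\circ g}=U_{g}^{-1}M_{\phi}U_{g}$. By (\ref{compact}) and the Cauchy--Schwarz inequality, $\Phi_{0}M_{\phi\circ g}=M_{\psi\circ g}\Phi_{0}$. So each operator
\[\Phi_{g}=(\widetilde{U}_{g}')^{-1}\Phi_{0}\widetilde{U}_{g}\]
satisfies $\Phi_{g}M_{\phi}=M_{\psi}\Phi_{g}$.

For $h\geq 0$, let $\mathcal{K}(h)$ be the norm closure in $L^{r}(Y)$ of the set of finite sums $\sum|Wf_{i}|^{2}$ with $\sum|f_{i}|^{2}=h$. This set is convex, so it is weakly closed. By (\ref{MZ}), applied to $W$ and $W^{-1}$, the norm of each of its elements lies between $\|W^{-1}\|^{-2}\|h\|_{r}$ and $\|W\|^{2}\|h\|_{r}$. Put $f=h^{1/2}$. Since $(U_{g}')^{-1}W-WU_{g}^{-1}$ is compact, (\ref{compact}) gives
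\[\Phi_{g}h=\wlim_{n}\sum_{A\in\mathcal{P}_{n}}\big|(U_{g}')^{-1}W(1_{A}U_{g}f)\big|^{2}=\wlim_{n}\sum_{A\in\mathcal{P}_{n}}\big|W(1_{g^{-1}A}f)\big|^{2}\in\mathcal{K}(h).\]

The closed convex hull of the $\Phi_{g}$ in the weak operator topology is compact, and it is invariant under $\Psi\mapsto(\widetilde{U}_{g}')^{-1}\Psi\widetilde{U}_{g}$. Since $G$ is amenable, it contains a fixed point $\Phi$. This operator intertwines $M_{\phi}$ and $M_{\psi}$, and $\Phi h\in\mathcal{K}(h)$ for every $h\geq 0$, which gives (\ref{cone}).
\end{proof}

\begin{lemma}\label{atoms}
If there is an operator $\Phi$ as in Lemma \ref{positive}, then $\bX\prec\bY$.
\end{lemma}
\begin{proof}
The positive bimeasure $(A,A')\mapsto\int_{A'}\Phi 1_{A}\,d\nu$ extends to a finite Borel measure on $X\times Y$. Disintegrating it over $Y$, we get finite measures $\theta_{y}$ on $X$ with $\Phi h(y)=\int h\,d\theta_{y}$. The function $a(x,y)=\theta_{y}(\{x\})$ is Borel. By the intertwining relations, for almost every $y$ we have $\phi\,\theta_{y}=\psi(y)\theta_{y}$ and $g_{*}(j_{g}^{1/r}\theta_{y})=j_{g}'(y)^{1/r}\theta_{gy}$. Hence, for almost every $y$ and all $x$ and $g$,
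\[(\phi(x)-\psi(y))a(x,y)=0,\qquad j_{g}'(y)\,a(gx,gy)^{r}=j_{g}(x)\,a(x,y)^{r}.\]
So the measure
\[\lambda_{1}(D)=\int\sum_{x\in D_{y}}a(x,y)^{r}\,d\nu(y)\]
is concentrated on $\{\phi(x)=\psi(y)\}$ and satisfies (b), and its second marginal is absolutely continuous with respect to $\nu$.

Let $A_{0}$ be a dyadic interval. Since $r>1$, the sums of $\theta_{y}(A)^{r}$ over $A\in\mathcal{P}_{n}$ with $A\subset A_{0}$ decrease to $\sum_{x\in A_{0}}a(x,y)^{r}$. By dominated convergence,
\[\lambda_{1}(A_{0}\times Y)=\lim_{n}\sum_{A\in\mathcal{P}_{n},\,A\subset A_{0}}\|\Phi 1_{A}\|_{r}^{r}.\]
By (\ref{cone}), the first marginal of $\lambda_{1}$ therefore has density between $b^{-1}$ and $b$. It remains to cut $\lambda_{1}$ down to an invariant set with bounded sections.

For $u\in L^{\infty}(\lambda_{1})$, let $\mathsf{E}u\in L^{\infty}(X)$ be the density of the first marginal of $u\lambda_{1}$. The map $\mathsf{E}$ is positive and weak$^{*}$ continuous, and (b) gives $\mathsf{E}(u\circ g)=(\mathsf{E}u)\circ g$. Let $\mathcal{Q}$ be the set of $u\geq 0$ in $L^{\infty}(\lambda_{1})$ such that
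\[\sum_{x:\,a(x,y)>0}u(x,y)\leq 1\quad\text{for almost every }y.\]
By the Lusin--Novikov theorem, $\{a>0\}$ is a countable disjoint union of Borel graphs over subsets of $Y$. It follows that $\mathcal{Q}$ is weak$^{*}$ compact. It is also convex and $G$-invariant.

Let $h\geq 0$ with $\int h\,d\mu=1$, and put $f(x,y)=a(x,y)h(x)^{1/r}$. Then
\[\int\sum_{x}f^{r}\,d\nu\geq b^{-1},\qquad\int\Big(\sum_{x}f\Big)^{r}d\nu\leq\|\Phi h^{1/r}\|_{r}^{r}\leq b.\]
Since $\sum_{x}f^{r}\leq(\max_{x}f)^{r-1}\sum_{x}f$, H\"older's inequality gives
\[\int\max_{x}f^{r}\,d\nu\geq\delta,\quad\text{where }\delta=b^{-(r+1)/(r-1)}.\]
The indicator of a Borel graph on which the maximum is attained is an element $u\in\mathcal{Q}$ with $\int h\,\mathsf{E}u\,d\mu\geq\delta$. As $h$ was arbitrary, no element of $L^{1}(X)$ separates the constant $\delta$ from the weak$^{*}$ closed convex set $\mathsf{E}(\mathcal{Q})-L^{\infty}(X)_{+}$. So $\{u\in\mathcal{Q}:\mathsf{E}u\geq\delta\}$ is nonempty. This set is convex, weak$^{*}$ compact and invariant. By amenability it contains an invariant function $u$.

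Let $\Omega=\{a>0,\ u>\delta/(2b)\}$. This set is invariant up to null sets, and almost all of its sections have at most $2b/\delta$ points. Since $u\leq\delta/(2b)+1_{\Omega}$ and $\mathsf{E}1\leq b$, the invariant function $\mathsf{E}1_{\Omega}$ is at least $\delta/2$. The measure $\lambda$ with density $1_{\Omega}(x,y)/(\mathsf{E}1_{\Omega})(x)$ with respect to $\lambda_{1}$ satisfies (a), (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Clearly (i) implies (ii). Compact operators on $L^{p}$ factor through $l^{p}$, by the theorem of Johnson quoted above, so (ii) implies (iii). By Lemmas \ref{positive} and \ref{atoms} and symmetry, (ii) implies (iv).

For the remaining implications, it is enough to show that $\bX^{\infty}$ is a retract of $\bY$. Indeed, $\bX^{\infty}$ is similar to $\bX^{\infty}\oplus\bX$, so Lemma \ref{decomp} then shows that $\bY$ is approximately similar to $\bY\oplus\bX$. The hypotheses are symmetric, so $\bX$ is approximately similar to $\bX\oplus\bY$, and (i) follows.

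Assume (iii), with isomorphism $W$. Let $\cA$ be generated by $\bX$, $\bY$, $W$ and $W^{-1}$. By Lemma \ref{rokhlin}, applied to $\bX$ and the trivial cocycle, we can choose $\rho$ so that $\bX^{\infty}$ is an exact retract of $\rho(\bX)$. Since $\rho$ vanishes on operators that factor through $l^{p}$, the operator $\rho(W)$ is a similarity between $\rho(\bX)$ and $\rho(\bY)$. The latter is a direct summand of $\rho(\bY)^{\infty}$, which is a retract of $\bY$ by Lemma \ref{retract}. Thus $\bX^{\infty}$ is a retract of $\bY$.

Finally, assume (iv) and that the actions are essentially free. By Lemma \ref{induce}, $\bX$ is an exact retract of some $\bY^{\beta}$. By freeness, Lemma \ref{rokhlin} applies to $\beta$, so $\bX$ is an exact retract of $\rho(\bY)$ for a suitable $\rho$. Amplifying the two intertwiners, we see that $\bX^{\infty}$ is an exact retract of $\rho(\bY)^{\infty}$. By Lemma \ref{retract}, it is a retract of $\bY$.
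\end{proof}

\begin{proof}[Proof of Corollary \ref{multiplicity}]
Take $G$ trivial, and let $\mu_{z}$ and $\nu_{z}$ be the conditional measures given $\phi=z$ and $\psi=z$. By Theorem \ref{main2}, it suffices to show that $\bX\prec\bY$ if and only if $\mu_{\phi}\ll\mu_{\psi}$ and, for some $N$, we have $m_{\phi}\leq Nm_{\psi}$ almost everywhere with respect to $\mu_{\phi}$.

Suppose that $\lambda$ and $\Omega$ are given, with $\#\Omega_{y}\leq N$. Then $\mu_{\phi}\ll\mu_{\psi}$ by (a) and (c). Disintegrate $\lambda$ over $z=\phi(x)=\psi(y)$. Almost every $\lambda_{z}$ is concentrated on $\Omega$, has first marginal $\mu_{z}$, and has second marginal absolutely continuous with respect to $\nu_{z}$. If $\nu_{z}$ is concentrated on a countable set $D$, then $\mu_{z}$ is concentrated on $\bigcup_{y\in D}\Omega_{y}$. So $m_{\phi}(z)\leq Nm_{\psi}(z)$. This inequality is trivial when $m_{\psi}(z)=\mathfrak{c}$.

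For the converse, we define measures $\lambda_{z}$. If $m_{\psi}(z)\leq\aleph_{0}$, list the atoms $x_{i}$ of $\mu_{z}$ and $y_{i}$ of $\nu_{z}$ by decreasing mass, breaking ties by position, and put
\[\lambda_{z}=\sum_{i}\mu_{z}(\{x_{i}\})\,\delta_{(x_{i},\,y_{\lceil i/N\rceil})}.\]
Otherwise, let $\nu_{z}'$ be the normalized nonatomic part of $\nu_{z}$. Let $\tau_{z}$ be the distribution function of $\nu_{z}'$ followed by the quantile function of $\mu_{z}$, and let $\lambda_{z}$ be the image of $\nu_{z}'$ under $y\mapsto(\tau_{z}(y),y)$. These choices are measurable in $z$. Since $y$ determines $z=\psi(y)$, the measure $\lambda=\int\lambda_{z}\,d\mu_{\phi}(z)$ is concentrated on a set with at most $N$ points over each $y$, and it satisfies (a), (b) and (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{ergodic}]
Take $G=\mathbb{Z}$ and $\phi=\psi=0$. Ergodic transformations of $[0,1]$ are aperiodic, so the actions are essentially free. Condition (b) says that $\lambda$ is invariant, and by ergodicity its second marginal is then $\nu$. Thus $\bX\prec\bY$ means that there is a joining which is finite-to-one over $Y$. Such a joining is a finite-to-one extension of $Y$ with $X$ as a factor. Conversely, any such extension projects to a joining of this kind, with fibers of bounded size by ergodicity of $Y$.
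\end{proof}

\section{Open problems}
\begin{problem}
Find an explicit complete invariant for similarity modulo compact operators of the invertible isometries of $L^{p}$ whose underlying transformations have periodic points, with unbounded periods.
\end{problem}
Statements (i)--(iii) of Theorem \ref{main2} are equivalent for these isometries, but (iv) is too weak, because the phases now matter. This can already be seen from $I$ and $-I$.

\begin{problem}
Let $G$ be a countable nonamenable group. For which nonsingular actions of $G$ is the representation $U$ on $L^{p}$ similar to $U\oplus U$ modulo compact operators?
\end{problem}
Theorem \ref{main1} applies to these representations, but the proof of Lemma \ref{rokhlin} does not.

\end{document}
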